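# The sharp logarithmic Sobolev constant under curvature, dimension and diameter bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal log-Sobolev constant for CD(K,N) spaces of diameter at most D. For every K, N and D it equals the optimal spectral gap of Kröger and Bakry–Qian. This solves a problem posed by Cavalletti and Mondino. In particular, the Payne–Weinberger and Zhong–Yang bound π²/D² holds for the log-Sobolev constant. We also obtain the sharp constant for all admissible Φ-entropies. In nonnegative curvature and finite dimension we prove sharp Sobolev inequalities and settle the equality case. The proofs for Φ-entropies and the equality case develop the translation envelope used by Lei, Li, Wu and Wu to compare Beckner inequalities.

## 1. Introduction

### Setting

Let $\mu$ be a probability measure on a metric space. Test functions are bounded and Lipschitz, $|\nabla f|$ is the local Lipschitz constant, and $\mathcal E(f)=\mu(|\nabla f|^2)$. Put
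$$
\Psi_2(f)=\tfrac12\operatorname{Ent}_\mu(f^2),\qquad 
\Psi_p(f)=\frac{\|f\|_p^2-\|f\|_2^2}{p-2}\quad(p>2).
$$
The spectral gap $\lambda(\mu)$ and the Sobolev constant $\sigma_p(\mu)$ are the largest constants in
$$
\lambda\operatorname{Var}_\mu(f)\le \mathcal E(f),\qquad \sigma_p\Psi_p(f)\le\mathcal E(f).
$$
The log-Sobolev constant is $\rho(\mu)=\sigma_2(\mu)$. For $\sigma_p$ it suffices to test $f\ge0$.

A $C^3$ function $\Phi$ on an open interval $I$ is *admissible* if $\Phi''>0$ and $1/\Phi''$ is concave (see [Cha]). Let $\rho_\Phi(\mu)$ be the largest constant in
$$
2\rho_\Phi\,\big[\mu(\Phi(f))-\Phi(\mu f)\big]\le \mu\big(\Phi''(f)|\nabla f|^2\big),
$$
where $f$ takes values in a compact subset of $I$. This family includes the Poincaré, Beckner and log-Sobolev inequalities. Linearizing at a constant gives $\sigma_p\le\lambda$ and $\rho_\Phi\le\lambda$.

Let $K\in\mathbb R$ and $1<N\le\infty$. A *CD(K,N) space* will mean either of the following.

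* A geodesically convex Riemannian manifold of dimension at most $N$, not necessarily complete, with a smooth positive probability density and Bakry–Émery tensor $\mathrm{Ric}_N\ge K$. Bounded open convex subsets of $\mathbb R^n$ are examples, with $K=0$.
* For $N<\infty$, an essentially non-branching metric probability space with full support satisfying the Lott–Sturm–Villani condition CD(K,N). This includes RCD(K,N) spaces.

Let $0<D<\infty$. If $K>0$ and $N<\infty$, we assume $D\le\pi\sqrt{(N-1)/K}$, which is no loss by the Bonnet–Myers theorem. Let $m_{K,N,D}$ be the probability measure on $(-D/2,D/2)$ with density proportional to
$$
\chi(r)^{N-1}\quad(N<\infty),\qquad e^{-Kr^2/2}\quad(N=\infty),
$$
where $\chi''+\frac K{N-1}\chi=0$, $\chi(0)=1$ and $\chi'(0)=0$. Set
$$
\lambda_{K,N,D}=\lambda(m_{K,N,D}).
$$
In particular, $\lambda_{0,N,D}=\pi^2/D^2$.

### Previous results

The sharp spectral gap bound for CD(K,N) spaces of diameter at most $D$ is $\lambda\ge\lambda_{K,N,D}$. It is due to Payne–Weinberger [PW], Zhong–Yang [ZY], Kröger [Kr], Chen–Wang [CW] and Bakry–Qian [BQ], and in the nonsmooth setting above to Cavalletti–Mondino [CM2].

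For the log-Sobolev constant, the following was known.

* If $K>0$, then $\rho\ge KN/(N-1)$ [BE, CM2]. This is sharp at maximal diameter.
* On closed $n$-manifolds with $\mathrm{Ric}\ge0$, Rothaus [R2] proved $\rho\ge\frac{4n}{(n+1)^2}\lambda$, and hence $\rho\ge\frac{4n}{(n+1)^2}\frac{\pi^2}{D^2}$. The analogous bounds for $\sigma_p$ also lose a factor (see [DEL]).
* Other non-sharp diameter bounds are due to Saloff-Coste [SC], Chung–Yau [CY] and Wang [W].
* Calderon [Cal] determined the optimal constant for $N=\infty$ up to universal factors. An unspecified factor likewise remains in the log-Sobolev part of [M, Theorem 1.1].

Cavalletti and Mondino proved $\rho\ge\alpha^{LS}_{K,N,D}$, where $\alpha^{LS}_{K,N,D}$ is the infimum of $\rho$ over all one-dimensional CD(K,N) measures of diameter at most $D$. They wrote [CM2, §1.3]:

> It is an interesting open problem, that we don't address here, to give an explicit expression of the quantity $\alpha^{LS}_{K,N,D}$ for general $K\in\mathbb R$, $N\ge1$, $D\in(0,\infty)$.

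To my knowledge, this has remained open even for $K=0$.

### New results

**Theorem 1.** *Every CD(K,N) space of diameter at most $D$ satisfies*
$$
\rho_\Phi(\mu)\ \ge\ \rho(\mu)\ \ge\ \lambda_{K,N,D}
$$
*for every admissible $\Phi$. Equality holds throughout for $m_{K,N,D}$. In particular,*
$$
\alpha^{LS}_{K,N,D}=\lambda_{K,N,D}.
$$

For $N=1$ the one-dimensional measures in [CM2] are uniform, so the constant is the classical $\pi^2/D^2$.

Since $\rho\le\lambda$, Theorem 1 is sharp in every subclass in which the spectral gap bound is sharp. Examples are convex domains in $\mathbb R^n$ and unweighted compact $n$-manifolds with $\mathrm{Ric}\ge K$ (see [AC2]).

In nonnegative curvature and finite dimension, more is true.

**Theorem 2.** *Let $2\le N<\infty$ and $p_N=2+\frac8{3N-5}$. Every CD(0,N) space of diameter at most $D$ satisfies*
$$
\|f\|_p^2\le\|f\|_2^2+(p-2)\frac{D^2}{\pi^2}\,\mathcal E(f),\qquad 2<p\le p_N, \tag{1}
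$$
*and the constant is optimal for each such $p$. Moreover,*
$$
\frac1{\rho(\mu)}\le\frac{3N-1}{3N+1}\cdot\frac{D^2}{\pi^2}+\frac2{3N+1}\cdot\frac1{\lambda(\mu)}. \tag{2}
$$
*Hence $\rho=\pi^2/D^2$ if and only if $\lambda=\pi^2/D^2$.*

An RCD(0,N) space has $\lambda=\pi^2/\mathrm{diam}^2$ exactly when it is a circle or a segment with uniform measure [HW, KKL]. By Theorem 2, these are also exactly the RCD(0,N) spaces with $\rho=\pi^2/\mathrm{diam}^2$. I do not claim that $p_N$ is the largest exponent for which (1) holds.

The method also covers potentials with a modulus of convexity. A *model* is a probability measure $m=e^{-U}dr$ on $(-D/2,D/2)$, where $U$ is even and $C^1$. Here $D=\infty$ is allowed.

**Theorem 3.** *Let $m$ be a model. Let $\mu=e^{-W}dx$ be a probability measure on an open convex set $\Omega\subset\mathbb R^n$ of diameter at most $D$, with $W\in C^1(\Omega)$. If*
$$
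\Big\langle\nabla W(y)-\nabla W(x),\frac{y-x}{|y-x|}\Big\rangle\ge2U'\Big(\frac{|y-x|}2\Big)\qquad(x\ne y), \tag{3}
$$
*then $\rho(\mu)\ge\lambda(m)$.*

**Corollary 4.**

(a) *Let $\Omega$ be a smooth, bounded, uniformly convex domain of diameter $D$. Let $\varphi_0$ be the $L^2$-normalized Dirichlet ground state of $-\Delta+q$, where $q\in C^\infty(\overline\Omega)$ is convex. Then $\rho(\varphi_0^2\,dx)\ge3\pi^2/D^2$.*

(b) *Let $\gamma_n$ be the standard Gaussian measure, and let $\nu$ be a probability measure supported in a closed ball of radius $R$ in $\mathbb R^n$. Then*
$$
\rho(\nu*\gamma_n)\ge\lambda_R:=\lambda\big(\tfrac12(\delta_{-R}+\delta_R)*\gamma_1\big).
$$
*Equality is attained in every dimension, and $\log\lambda_R=-R^2/2+O(\log R)$ as $R\to\infty$.*

Part (a) strengthens the fundamental gap theorem [AC1] to a log-Sobolev inequality. The Bakry–Émery argument of [GLL] gives $2\pi^2/D^2$. Part (b) gives the optimal constant in the dimension-free inequality of [CCN], whose bound was $1/\rho\le6(4R^2+1)e^{4R^2}$.

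### Method

Lei, Li, Wu and Wu [LLWW] compare Beckner inequalities with exponents in $[1,2]$. They replace a functional by its supremum over the translates $f+c$, which all have the same energy, and adjoin the variance at $c=\infty$. The first-order condition at the best translate then controls a term that has no pointwise sign.

Section 2 uses this idea to compare entropy quantitatively with Sobolev functionals, and to dominate all Φ-entropies. Section 3 maximizes the envelope to obtain a nonlinear equation, and then maximizes an increment of the solution over translates of a subinterval. The first-order condition for that translation cancels the nonlinearity. This step is a form of the two-point maximum principle of Andrews and Clutterbuck [AC1, AC2]. Section 4 passes from intervals to general spaces by localization.

The entropy envelope also appears in [BG]. Maximum principles were applied to log-Sobolev extremals in [CY].

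## 2. The translation envelope

For bounded $f\ge0$ and $p\ge2$, define
$$
M_p(f)=\sup_{c\ge0}\Psi_p(f+c).
$$
Taylor expansion of $c^2\Psi_p(1+f/c)$ gives, for any bounded $f$,
$$
\Psi_p(f+c)=\operatorname{Var}(f)+O_p\big(\|f\|_\infty^3/c\big)\qquad(c>2\|f\|_\infty). \tag{4}
$$
We set $\Psi_p(f+\infty)=\operatorname{Var}(f)$. The supremum is then attained in $[0,\infty]$, and $M_p\ge\operatorname{Var}$. Since $\mathcal E(f+c)=\mathcal E(f)$, test functions satisfy
$$
\sigma_pM_p(f)\le\mathcal E(f). \tag{5}
$$

**Proposition 5.** *For every probability measure, every bounded $f\ge0$ and every $p>2$,*
$$
M_p(f)-M_2(f)\ \ge\ \frac{p-2}{2p}\,\big(M_2(f)-\operatorname{Var}(f)\big).
$$

*Proof.* The claim is clear if $M_2(f)=\operatorname{Var}(f)$. Otherwise $M_2(f)=\Psi_2(u)$, where $u=f+c$ and $c<\infty$. By homogeneity assume $\mu(u^2)=1$. Write
$$
E=\mu(u^2\log u)=M_2(f),\qquad E_2=\mu(u^2\log^2u).
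$$

*Step 1: the first-order condition.* The right derivative of $s\mapsto\Psi_2(u+s)$ at $0$ is $2\mu(u\log u)$, so $\mu(u\log u)\le0$. Thus $0\le\mu(u)\le\mu(u-u\log u)$, and Cauchy–Schwarz gives $\mu(u)^2\le1-2E+E_2$. Equivalently,
$$
E_2-E\ge E-\operatorname{Var}(f). \tag{6}
$$

*Step 2: a further translation.* Put $\delta=(p-2)/p\in(0,1)$ and $s=\delta/(1-\delta)$, so that $p-2=2s$. The exponent conjugate to $p$ is $2/(1+\delta)$. Hölder's inequality therefore gives
$$
\|u+s\|_p\ge\mu\big((u+s)u^{1+\delta}\big).
$$
Use $a^2\ge2(1+s)a-(1+s)^2$ with $a=\|u+s\|_p$. Subtracting $\|u+s\|_2^2=1+2s\mu(u)+s^2$ and dividing by $2s$, we get
$$
M_p(f)\ge\Psi_p(u+s)\ge
\mu\left(\frac{u^{2+\delta}-u^2}{\delta}+\frac{u^{1+\delta}-\delta u^2}{1-\delta}-u\right). \tag{7}
$$

*Step 3: a pointwise inequality.* We claim that for $x\ge0$,
$$
\frac{x^{2+\delta}-x^2}{\delta}+\frac{x^{1+\delta}-\delta x^2}{1-\delta}-x
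\ \ge\ x^2\log x+\frac\delta2x^2(\log^2x-\log x)+\frac\delta4(x^2-1). \tag{8}
$$
Let $g(\tau)$ be the left side minus the right side, divided by $x^2$, at $x=e^\tau$. Then $g(0)=0$ and
$$
g'(\tau)=(e^{\delta\tau}-1-\delta\tau)(1-e^{-\tau})+\delta e^{-\tau}(\sinh\tau-\tau).
$$
Both terms have the sign of $\tau$, so $g\ge0$. The case $x=0$ follows by continuity.

Combining (7), (8) and (6),
$$
M_p(f)\ge E+\frac\delta2(E_2-E)\ge E+\frac\delta2\big(E-\operatorname{Var}(f)\big).\qquad\blacksquare
$$

**Proposition 6.** *Let $\Phi$ be admissible on $I$, and let $f$ take values in a compact subset of $I$. Put $u=G(f)$, where $G'=\sqrt{\Phi''}$. Then*
$$
2\big[\mu(\Phi(f))-\Phi(\mu f)\big]\le\sup_{c\in\mathbb R}\Psi_2(u+c). \tag{9}
$$
*Consequently $\rho_\Phi(\mu)\ge\rho(\mu)$ on every metric probability space.*

*Proof.* Let $F=G^{-1}$ and $w=F'>0$. Then
$$
(\Phi'\circ F)'=1/w,\qquad w'=\tfrac12(1/\Phi'')'\circ F.
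$$
Thus $w'$ is nonincreasing, so $w$ is concave. Let $J=[\inf u,\sup u]$. For $a,t\in J$ put
$$
B(t,a)=\Phi(F(t))-\Phi(F(a))-\Phi'(F(a))\big(F(t)-F(a)\big)
=\int_a^t\!\!\int_a^s\frac{w(s)}{w(r)}\,dr\,ds .
$$
Convexity of $\Phi$ gives $\mu(\Phi(f))-\Phi(\mu f)\le\mu(B(u,a))$ for every $a\in J$.

Set $\kappa=w'(a)/w(a)$ and $P_a(t)=1+\kappa(t-a)$. Concavity gives $P_a\ge w/w(a)>0$ on $J$, so $w/P_a$ is maximal at $a$. The superlevel sets of $w/P_a$ are intervals, because $w-\theta P_a$ is concave for every $\theta$. Hence
$$
\frac{w(s)}{w(r)}\le\frac{P_a(s)}{P_a(r)}\qquad\text{whenever $r$ lies between $a$ and $s$.}
$$
Integrating, we obtain
$$
B(t,a)\le\frac{P_a(t)^2\log P_a(t)^2-P_a(t)^2+1}{4\kappa^2}, \tag{10}
$$
where the right side means $(t-a)^2/2$ if $\kappa=0$.

It remains to choose the translation. The continuous function
$$
a\longmapsto\mu\big[(u-a)(1+P_a(u))\big]
$$
is nonnegative at $\min J$ and nonpositive at $\max J$. Choose $a$ where it vanishes.

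If $\kappa=0$, then $a=\mu(u)$. The integral of the right side of (10) is $\frac12\operatorname{Var}(u)$, and (9) follows from (4).

If $\kappa\ne0$, then $\mu(P_a(u)^2)=1$, and $P_a(u)=\kappa(u+c)$ with $c=1/\kappa-a$. The integral is $\frac12\Psi_2(u+c)$, and (9) follows again.

The last assertion holds because $\mathcal E(u+c)=\mu(\Phi''(f)|\nabla f|^2)$ for every $c$. ∎

## 3. Inequalities on an interval

In this section $\mu=e^{-V}dx$ is a probability measure on $[0,\ell]$, with $V\in C^1[0,\ell]$, and $Lv=v''-V'v'$. A *Neumann solution* of an equation is a solution in $C^2[0,\ell]$ whose derivative vanishes at both endpoints.

For $p=2$, the following alternative is due to Rothaus [R1]. The envelope gives a short proof for all $p\ge2$.

**Lemma 7.** *Let $p\ge2$ and $\sigma=\sigma_p(\mu)$. Then $\sigma>0$, and at least one of the following holds.*

(i) *The equation $Lv=-\sigma v$ has a nonconstant Neumann solution.*

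(ii) *The equation $Lu=-\sigma H_p(u)$ has a positive nonconstant Neumann solution. Here $H_2(u)=u\log u$, and $H_p(u)=(u^{p-1}-u)/(p-2)$ for $p>2$.*

*Proof.* The set
$$
\mathcal K=\{g\in H^1(0,\ell):\ \min g=0,\ \mathcal E(g)\le1\}
$$
is compact in the uniform norm. By (4), the map $(g,c)\mapsto\Psi_p(g+c)$ is continuous on $\mathcal K\times[0,\infty]$. Its supremum is $1/\sigma$, by homogeneity and the density of Lipschitz functions in $H^1$. The supremum is positive and is attained at some $(g,c)$. Hence $\sigma>0$ and $g$ is nonconstant.

If $c=\infty$, then $g$ minimizes the nonnegative functional $\mathcal E-\sigma\operatorname{Var}$ on $H^1$. So $v=g-\mu(g)$ satisfies (i).

If $c<\infty$, then $u=(g+c)/\|g+c\|_p\ge0$ minimizes the nonnegative functional $\mathcal E-\sigma\Psi_p$ on $H^1$. Therefore
$$
\mu(u'h')=\sigma\mu(H_p(u)h)\qquad(h\in H^1).
$$
Since $H_p(u)$ is continuous, $u$ is a Neumann solution of the equation in (ii). At a zero of $u$ we would also have $u'=0$. On bounded sets $H_p$ has modulus of continuity $O(t\log(1/t))$, so Osgood's uniqueness theorem would give $u\equiv0$. Thus $u>0$. ∎

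**Proposition 8.** *Let $m=e^{-U}dr$ be a model on $(-D/2,D/2)$, and let $\ell<D$. If*
$$
V'(y)-V'(x)\ge2U'\Big(\frac{y-x}2\Big)\qquad(0\le x<y\le\ell), \tag{11}
$$
*then $\rho(\mu)\ge\lambda(m)$.*

*Proof.* Apply Lemma 7 with $p=2$, and put $v=\log u$ in case (ii). In both cases we obtain a nonconstant Neumann solution of
$$
v''-V'v'+\varepsilon\,(v')^2=-\rho v,\qquad\varepsilon\in\{0,1\}. \tag{12}
$$
Reflecting the interval preserves (11). We may therefore assume that $v(y)>v(x)$ for some $x<y$.

*The comparison function.* We may assume $\lambda(m)>0$. Fix $0<\theta<\lambda(m)$, and let $\phi$ be the odd solution of
$$
\phi''-U'\phi'=-\theta\phi,\qquad\phi(0)=0,\quad\phi'(0)=1 .
$$
We claim that $\phi'>0$ on $[0,D/2)$. Suppose that $\phi'(r_0)=0$. Let $g$ equal $\phi$ on $[-r_0,r_0]$, extended continuously by constants. Then $g$ is odd, and integration by parts gives
$$
\int (g')^2dm=\theta\int_{-r_0}^{r_0}\phi^2dm\le\theta\operatorname{Var}_m(g).
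$$
This contradicts $\theta<\lambda(m)$ and proves the claim. It follows that
$$
A=\sup_{x<y}\frac{v(y)-v(x)}{2\phi((y-x)/2)}\in(0,\infty).
$$

*The best translate.* Fix $0<a<A$. Maximize
$$
Z(c,r)=v(c+r)-v(c-r)-2a\phi(r)
$$
over all subintervals $[x,y]=[c-r,c+r]$ of $[0,\ell]$. The maximum is positive, so $r>0$ at a maximizer.

If $y=\ell$, then $\partial_yZ=-a\phi'(r)<0$, and decreasing $y$ increases $Z$. If $x=0$, then $\partial_xZ=a\phi'(r)>0$, and increasing $x$ increases $Z$. So the maximizer is interior. The conditions $Z_c=0$, $Z_r=0$ and $Z_{rr}\le0$ give
$$
v'(x)=v'(y)=a\phi'(r),\qquad v''(y)-v''(x)\le2a\phi''(r).
$$

Subtract (12) at $x$ from (12) at $y$. The quadratic terms cancel because $v'(x)=v'(y)$. Using (11),
$$
\begin{aligned}
\rho\,\big(v(y)-v(x)\big)&=-\big(v''(y)-v''(x)\big)+\big(V'(y)-V'(x)\big)a\phi'(r)\\
&\ge2a\big(-\phi''(r)+U'(r)\phi'(r)\big)=2a\theta\phi(r).
\end{aligned}
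$$
The left side is at most $2\rho A\phi(r)$. Hence $\rho\ge\theta a/A$. Let $a\uparrow A$, and then $\theta\uparrow\lambda(m)$. ∎

**Proposition 9.** *Let $2\le N<\infty$. If $V$ is smooth on $[0,\ell]$ and $V''\ge (V')^2/(N-1)$, then $\sigma_p(\mu)\ge\pi^2/\ell^2$ for $2<p\le p_N$.*

*Proof.* Write $\sigma=\sigma_p(\mu)$. As in [PW], we differentiate the Euler–Lagrange equation. All integrals in this proof are with respect to Lebesgue measure. By Wirtinger's inequality, it suffices to find $z\not\equiv0$ with $z(0)=z(\ell)=0$ and $\int (z')^2\le\sigma\int z^2$.

In case (i) of Lemma 7, take $z=v'$. Then $z''-(V'z)'=-\sigma z$. Multiplying by $z$ and integrating gives
$$
\sigma\int z^2=\int (z')^2+\frac12\int V''z^2\ge\int (z')^2.
$$

In case (ii), put $v=u^{2-p}$ and $b=(p-1)/(p-2)$. Then $v$ is smooth and positive, and
$$
v''-V'v'-b\,(v')^2/v=\sigma(1-v).
$$
Let $y=v'$, $t=y/v$ and $z=y/\sqrt v$. All three vanish at the endpoints, and $ty=z^2$. Differentiating the equation gives
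$$
\sigma y=-y''+V'y'+V''y+2bty'-bt^2y. \tag{13}
$$
We use the identities
$$
y't'=(z')^2-\tfrac14t^2z^2,\qquad 2ty'=(z^2)'+tz^2,\qquad (t^2y)'=3t^2y'-2t^2z^2 .
$$
After integration by parts, they give
$$
-\int y''t=\int\big((z')^2-\tfrac14t^2z^2\big),\qquad
\int V'y't=\tfrac12\int(V't-V'')z^2,\qquad
\int t^2y'=\tfrac23\int t^2z^2 .
$$
Multiplying (13) by $t$ and integrating therefore yields
$$
\sigma\int z^2=\int (z')^2+\int\Big[\frac{V''}2+\frac{V't}2+\Big(\frac b3-\frac14\Big)t^2\Big]z^2 .
$$
The bracket is at least
$$
\frac1{2(N-1)}\Big(V'+\frac{N-1}2t\Big)^2+\Big(\frac b3-\frac{N+1}8\Big)t^2 .
$$
This is nonnegative, because $p\le p_N$ is equivalent to $b\ge3(N+1)/8$. ∎

## 4. Proofs of the main results

We use the following theorem of Klartag [Kl, Theorem 1.2] for manifolds, and of Cavalletti–Mondino [CM1, Theorem 5.1] for metric measure spaces.

**Localization theorem.** *Let $\mu$ be the measure of a CD(K,N) space of diameter at most $D<\infty$. Let $h$ be bounded and measurable, with $\mu(h)=0$. Then $\mu=\int\mu_\alpha\,dQ(\alpha)$ is a mixture of probability measures satisfying $\mu_\alpha(h)=0$. Almost every $\mu_\alpha$ is either a point mass or is carried by a minimizing geodesic. In the latter case it has, in arclength, a positive continuous density $\omega$ on an open interval of length at most $D$. If $N<\infty$, then*
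$$
\big(\omega^{1/(N-1)}\big)''+\frac K{N-1}\,\omega^{1/(N-1)}\le0 \tag{14}
$$
*in the sense of distributions. If $N=\infty$, then $\omega$ is smooth and $-(\log\omega)''\ge K$.*

The next reduction is standard; compare [CM2].

**Lemma 10.** *Fix $p\ge2$. Suppose that $\sigma_p\ge s$ for every probability measure $e^{-V}dx$ on a compact interval of length less than $D$ such that $V$ is smooth and*
$$
V''\ge K+\frac{(V')^2}{N-1}, \tag{15}
$$
*where the last term is $0$ if $N=\infty$. Then $\sigma_p\ge s$ on every CD(K,N) space of diameter at most $D$.*

*Proof.* First consider a density $\omega$ as in the localization theorem, restricted to a compact subinterval of its open interval. If $N<\infty$, mollify $\omega^{1/(N-1)}$. This preserves the linear inequality (14) on the subinterval, and for smooth densities (14) is equivalent to (15). If $N=\infty$, no smoothing is needed. For a fixed test function, the inequality $s\Psi_p\le\mathcal E$ passes to the limit, first as the mollification is removed and then as the subinterval increases. So it holds for $\omega$.

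Now let $f\ge0$ be a test function on the space, with $\|f\|_p=1$. Localize with $h=f^p-1$, so that $\mu_\alpha(f^p)=1$. Under this normalization $\Psi_p(f)$ is the integral of $(1-f^2)/(p-2)$, or of $f^2\log f$ if $p=2$. Hence
$$
\Psi_p^\mu(f)=\int\Psi_p^{\mu_\alpha}(f)\,dQ(\alpha).
$$
Point masses contribute zero. Along a unit-speed geodesic, the derivative of $f$ is bounded by $|\nabla f|$ almost everywhere. Thus $s\Psi_p^{\mu_\alpha}(f)\le\mu_\alpha(|\nabla f|^2)$, and integrating in $\alpha$ finishes the proof. ∎

**Proof of Theorem 1.** We check that (15) implies (11) for the model $m_{K,N,D}$. If $N=\infty$, then $U'(r)=Kr$ and this is immediate.

If $N<\infty$, then $U'=-(N-1)\chi'/\chi$. Translate $[x,y]$ to $[-r,r]$, and let $j(s)=\chi(s)/\chi(r)$. By (15) and completing the square,
$$
\begin{aligned}
V'(r)-V'(-r)&=\int_{-r}^r\big(j^2V''+2jj'V'\big)\\
&\ge\int_{-r}^r\big(Kj^2-(N-1)(j')^2\big)\\
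&=-(N-1)\big[jj'\big]_{-r}^r=2U'(r).
\end{aligned}
$$
Proposition 8 and Lemma 10 now give $\rho\ge\lambda_{K,N,D}$, and Proposition 6 gives $\rho_\Phi\ge\rho$.

The model is itself a CD(K,N) space of diameter $D$. For it we therefore have
$$
\lambda_{K,N,D}\le\rho\le\rho_\Phi\le\lambda=\lambda_{K,N,D}.\qquad\blacksquare
$$

**Proof of Theorem 2.** Proposition 9 and Lemma 10 give (1). The constant is optimal because $\sigma_p\le\lambda=\pi^2/D^2$ for the uniform measure on $[0,D]$.

For $p=p_N$ we have $\frac{p-2}{2p}=\frac2{3N-1}$. Proposition 5 and (5) give, for every test function $f\ge0$,
$$
\begin{aligned}
(3N+1)\Psi_2(f)&\le(3N+1)M_2(f)\\
&\le(3N-1)M_p(f)+2\operatorname{Var}(f)\\
&\le\Big((3N-1)\frac{D^2}{\pi^2}+\frac2\lambda\Big)\mathcal E(f).
\end{aligned}
$$
This is (2). Since $\lambda\ge\sigma_p\ge\pi^2/D^2$, it follows that $\rho\ge\pi^2/D^2$, with strict inequality if $\lambda>\pi^2/D^2$. Together with $\rho\le\lambda$, this proves the last assertion. ∎

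For $K=0$ and $N<\infty$, this gives a second proof of Theorem 1 that does not use Proposition 8.

**Proof of Theorem 3.** Exhaust $\Omega$ by relatively compact open convex sets. This reduces the claim to the case where $\Omega$ and $W$ are bounded.

Let $f\ge0$ satisfy $\mu(f^2)=1$. Normalized Lebesgue measure on $\Omega$ is CD(0,∞). Localize it with $h=(f^2-1)e^{-W}$, multiply the resulting measures by $e^{-W}$, and renormalize. This writes $\mu$ as a mixture of probability measures $\mu_\alpha$ with $\mu_\alpha(f^2)=1$.

Each $\mu_\alpha$ that is not a point mass lies on a segment. Its potential there is the restriction of $W$ plus a smooth convex function, so (3) gives (11). Proposition 8 applies on every compact subinterval of the open segment. Exhausting the segment and integrating in $\alpha$, as in Lemma 10, gives $\lambda(m)\Psi_2(f)\le\mathcal E(f)$. ∎

**Proof of Corollary 4.** (a) Andrews and Clutterbuck [AC1] proved that
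$$
\Big\langle\nabla\log\varphi_0(y)-\nabla\log\varphi_0(x),\frac{y-x}{|y-x|}\Big\rangle
\le-\frac{2\pi}D\tan\frac{\pi|y-x|}{2D}.
$$
This is (3) for $W=-2\log\varphi_0$ and the model with density proportional to $\cos^2(\pi r/D)$. The spectral gap of this model is the Dirichlet gap of an interval of length $D$, namely $3\pi^2/D^2$.

(b) Center the ball at $0$. Up to an additive constant, the potential of $\nu*\gamma_n$ is
$$
W(x)=\frac{|x|^2}2-\log\int e^{\langle x,z\rangle-|z|^2/2}\,d\nu(z).
$$
Along a line $x+se$ with $|e|=1$, let $a(s)$ be the derivative of the logarithmic term. Then $a$ and $a'$ are the mean and variance of $\langle z,e\rangle$ under a tilt of $\nu$. Hence $0\le a'\le R^2-a^2$. Either $a$ is constant, or $a=R\tanh\beta$ with $0\le\beta'\le R$.

For $\beta_2\ge\beta_1$ we have $\tanh\beta_2-\tanh\beta_1\le2\tanh\frac{\beta_2-\beta_1}2$. Therefore
$$
a(s+r)-a(s-r)\le2R\tanh(Rr).
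$$
So (3) holds with $U'(r)=r-R\tanh(Rr)$. The corresponding model is $m=\frac12(\delta_{-R}+\delta_R)*\gamma_1$, and Theorem 3 gives the inequality. For $\nu=\frac12(\delta_{-Re_1}+\delta_{Re_1})$, testing functions of $x_1$ gives $\rho\le\lambda\le\lambda_R$, so equality holds.

It remains to estimate $\lambda_R$. Let $\eta=\delta_R*\gamma_1$ and $q_R=\eta((-\infty,0])$. If $g$ vanishes on $(-\infty,0]$, then Cauchy–Schwarz and the Gaussian Poincaré inequality give
$$
q_R\,\eta(g^2)\le\operatorname{Var}_\eta(g)\le\eta\big((g')^2\big).
$$
On $[0,\infty)$ we have $\eta/2\le m\le\eta$. Applying this to $f-f(0)$ on each half-line gives $\lambda_R\ge q_R/2$. The test function $\max(-1,\min(Rr,1))$ gives $\lambda_R=O(Re^{-R^2/2})$. Since $\log q_R=-R^2/2+O(\log R)$, the claim follows. ∎
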